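\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\spl}{\operatorname{split}}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\dd}{\,\mathrm d}

\title{Polynomial-Time Estimation of Gaussian-Smoothed Densities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the estimation of a density $f=\pi*N(0,I_d)$ when the mixing distribution $\pi$ is unknown and the dimension is large. If most of the mass of $\pi$ lies in $k$ balls of radius $r$, we construct an estimator with $L_1$ error $O(\eps)$ in time polynomial in $d$, $k$, $e^{r^2}$ and $1/\eps$. It can also be stored, evaluated and sampled at polynomial cost. Nothing is assumed about the positions or masses of the balls, or about the rest of $\pi$. In particular, every mixture of $k$ Gaussians with identity covariance can be learned in total variation in time $\mathrm{poly}(d,k,1/\eps)$. The earlier algorithms known to us need quasi-polynomial time or a restriction on the means. As a corollary, we cluster such mixtures in polynomial time at the optimal order of separation.
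\end{abstract}

\section{\uppercase{Introduction}}

A density estimator is useful only if it can be built, stored and evaluated at reasonable cost. For H\"older densities in low dimension, Turner, Liu and Rigollet \cite{TLR} meet these demands by replacing an accurate estimator with a piecewise polynomial. In this work, we ask what can be done when every resource, including the sample size, must be polynomial in the dimension. We treat the densities that have the form of a Gaussian kernel density estimator, namely convolutions of an unknown distribution with a Gaussian. We show that they can be estimated in polynomial time whenever the unknown distribution has a polynomial covering number. The estimator is again assembled from local polynomials, but the cells, and a small space of polynomials on each cell, are learned from the data.

\subsection{Background and related work}

The estimator of \cite{TLR} uses exponentially many cells in the dimension $d$, and $\binom{\ell+d}{d}$ coefficients per cell for degree $\ell$. For H\"older classes this costs little, since estimation already requires exponentially many samples. A large literature speeds up the evaluation of a kernel density estimator (KDE), by series expansions \cite{GS} and, in high dimension, by coresets \cite{PT}, hashing \cite{CKNS} and random features \cite{MSW}. These methods inherit the statistical error of the KDE, which needs exponentially many samples in $d$ even to estimate a single Gaussian in $L_1$.

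The basic model that escapes this curse is the Gaussian location mixture
\begin{equation}\label{eq:model}
f(x)=\int\varphi(x-\mu)\dd\pi(\mu),\qquad x\in\R^d,
\end{equation}
where $\varphi$ is the standard Gaussian density. If $\pi$ has $k$ atoms, then $\tilde O(kd/\eps^2)$ samples suffice for total variation error $\eps$ \cite{ABH}. For general $\pi$, the risk of the nonparametric maximum likelihood estimator is controlled by the size of the support \cite{SG}. Neither estimator is known to be computable in polynomial time.

Whether mixtures of $k$ such Gaussians can be learned in time $\mathrm{poly}(d,k,1/\eps)$ has been a central question of algorithmic density estimation. The algorithm of \cite{SOAJ} takes time exponential in $k$. Diakonikolas and Kane \cite{DK20} reduced this to quasi-polynomial time. Gatmiry, Kelner and Lee \cite{GKL} obtained quasi-polynomial time for mixing distributions supported on $k$ balls of constant radius, under a minimum weight assumption. Polynomial time was reached by Liu and Li \cite{LL} for means separated by $(\log k)^{1/2+c}$, and by Diakonikolas and Kane \cite{DK25} for $k$ means that all lie in one ball of radius $O(\sqrt{\log k})$. For unknown, arbitrary covariances, there are superpolynomial statistical query lower bounds \cite{DKS17}.

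Our approach is closest to \cite{LL,DK25}. From them we take the idea of compressing moment tensors of logarithmic order one factor at a time, which gives a tensor train \cite{Ose}. The idea of testing the difference of two samples is from \cite{LL}. In those works the compression has small rank because there are only $k$ components, and it can be estimated because the means to which it is applied are bounded. We add a test that removes the need for both facts, so that the compression applies to every mixing distribution. We also give a method for fitting a density in a linear space that tolerates arbitrary contamination. It combines a positive semidefinite parametrization, as in \cite{MBR}, with the Frank--Wolfe method for nonconvex objectives \cite{LJ}.

\subsection{Results}

Following the criteria of \cite{TLR}, we want an estimator $\tilde f$ for which each of the following is polynomial.
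\begin{enumerate}
\item (\textbf{Samples}) The sample size needed for a given accuracy.
\item (\textbf{Space}) The length of the description of $\tilde f$.
\item (\textbf{Queries}) The time to evaluate $\tilde f$.
\item (\textbf{Preprocessing}) The time to construct $\tilde f$.
\end{enumerate}
Our only requirement on $\pi$ is the following. The parameters $k\ge1$, $r\ge0$ and $0<\eps\le1/100$ are given, and the balls are unknown.

\begin{assumption}\label{ass}
There are $k$ closed Euclidean balls of radius $r$ whose union has $\pi$-measure at least $1-\eps^2$.
\end{assumption}

\begin{theorem}\label{thm:main}
Let $f$ be given by \eqref{eq:model}, where $\pi$ satisfies Assumption~\ref{ass}, and put $P=dke^{r^2}/\eps$. There is an algorithm that uses $P^{O(1)}$ samples from $f$ and $P^{O(1)}$ time, and returns a positive function $\tilde f$ such that, with probability at least $0.9$,
\[
\|\tilde f-f\|_1\le30\,\eps .
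\]
The function $\tilde f$ is described by $P^{O(1)}$ numbers and can be evaluated in time $P^{O(1)}$. On the same event, one can sample in expected time $P^{O(1)}$ from a distribution within $O(\eps)$ of $f$ in total variation.
\end{theorem}

The case $r=0$ covers all mixtures of $k$ Gaussians with identity covariance, in time $\mathrm{poly}(d,k,1/\eps)$. The time remains polynomial for $r=O(\sqrt{\log(dk/\eps)})$. The theorem also covers continuous mixtures. For example, if $\pi$ is supported on a set of doubling dimension $p$ and diameter $\Delta$, the time is $\mathrm{poly}(d,(2+\Delta)^p,1/\eps)$.

When $d\ge r^2$, a power of each factor of $P$ is needed for statistical reasons. Estimating one mean takes $\Omega(d/\eps^2)$ samples, and estimating the weights of $k$ well-separated means, or of $e^{\Omega(r^2)}$ such means inside one ball, takes a proportional number of samples. The running time is thus polynomial in the minimax sample complexity. We do not attain the minimax rate itself: the exponent in Theorem~\ref{thm:main} is a large absolute constant. Also, $\tilde f$ is not itself a Gaussian mixture.

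The cells are found by the next theorem, which makes no assumption on $\pi$.

\begin{theorem}\label{thm:list}
Let $\pi$ be any distribution on $\R^d$, let $r\ge0$ and let $0<w\le1/100$. From samples of $f$, one can compute in time $(d/w)^{O(1)}$ a list of $O(w^{-1}\log(1/w))$ points with the following property. With probability at least $1-w$, the center of every ball of radius $r$ and $\pi$-measure at least $w$ is within
\[
C\big(r+\sqrt{\log(d/w)}\big)
\]
of a point of the list.
\end{theorem}

For $r=0$ this is list-decodable mean estimation in which the outliers are Gaussians with arbitrary means. With unrestricted outliers, error $O(\sqrt{\log(1/w)})$ is achievable in quasi-polynomial time, and statistical query algorithms cannot achieve it in polynomial time \cite{DKS18}.

\subsection{Setup and notation}

We write a sample as $X=\mu+g$, with $\mu\sim\pi$ and $g\sim N(0,I_d)$ independent. Any other known common covariance reduces to this case by a linear map. We write $|\cdot|$ for the Euclidean norm of a vector or tensor, and $\|\cdot\|$ and $\|\cdot\|_F$ for the operator and Frobenius norms. For measures, $\rho'\le\rho$ means that $\rho'(A)\le\rho(A)$ for all Borel sets $A$. For a density $\nu$, $\E_\nu$ is the expectation under $\nu$. The constant $C$ may change from line to line; it and all implied constants are absolute. Algorithms use real arithmetic and may draw Gaussian variables, evaluate elementary functions and diagonalize symmetric matrices in polynomial time. Different steps use fresh samples.

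\section{\uppercase{Efficient estimation of Gaussian-smoothed densities}}

We use repeatedly the classical fact that one Gaussian observation can be turned into several independent, noisier ones (see, e.g., \cite{Nem}). For an integer $s$ and fresh standard Gaussian vectors $g_1,\dots,g_s$ with average $\bar g$, define
\[
\spl(x)=\big(x/\sqrt s+g_i-\bar g\big)_{i=1}^s .
\]

\begin{lemma}\label{lem:split}
If $X\sim N(v,I_d)$, then the $s$ entries of $\spl(X)$ are independent with law $N(v/\sqrt s,I_d)$.
\end{lemma}

\begin{proof}
They are jointly Gaussian with the stated mean. The cross-covariance of entries $i$ and $i'$ is $(1/s+\one\{i=i'\}-1/s)I_d$.
\end{proof}

\noindent\textbf{Construction of $\tilde f$} (\textit{informal}):
\begin{enumerate}
\item \textsc{Locate}: Find centers $c$ such that most of $\pi$ lies within distance $O(\sqrt{\log P})$ of them.
\item \textsc{Compress}: Around each center, learn a space of dimension $P^{O(1)}$ of polynomials of degree $O(\log P)$.
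\item \textsc{Fit}: Multiply these polynomials by $\varphi(x-c)$, and fit $f$ using the resulting functions.
\end{enumerate}

The part of $f$ that comes from means near $c$ equals $\varphi(x-c)$ times a function that is well approximated by a polynomial of degree $O(\log P)$. The coefficients of this polynomial are moment tensors with $d^{O(\log P)}$ entries, so they must be compressed. The difficulty is that distant means, however light, can dominate moments of this order, and we cannot tell which samples they produce.

We handle this with a test based on inner products of independent copies. For feature vectors of dimension $m$, the noise in such an inner product is of order $\sqrt m$, while their squared norm is of order $m$. The test therefore brings the trace of the relevant second moment matrix down to about $\sqrt m$. A matrix with so small a trace has few large eigenvalues, whatever $\pi$ may be. The same test drives the first step.

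\subsection{Compression of moment tensors}\label{sec:compress}

Fix an integer $\ell\ge\max(4,\log d)$ and let $s=10\ell$. Let $\rho$ be any distribution on $\R^d$. In this subsection an \emph{observation} consists of $s$ vectors that, given a hidden $z\sim\rho$, are independent with law $N(z,I_d)$. We arrange it into ten blocks $\bZ^1,\dots,\bZ^{10}$ of $\ell$ vectors each. With the constant $C_0\ge1$ of Lemma~\ref{lem:smallball}, put
\[
\delta=e^{-12\ell},\qquad K=\big\lceil9d\,(6C_0^4)^{2\ell}\delta^{-4}\big\rceil,\qquad
\Theta=6^\ell\sqrt{Kd},\qquad\Lambda=C_0^{4\ell}\Theta .
\]
These choices give $K\ge d$, $K,\Lambda\le e^{C\ell}$ and $\Lambda/K\le\delta^2/3$.

We construct matrices $A_1,\dots,A_\ell$, each with at most $K$ rows, which are orthonormal. For a block $\bZ=(Z_1,\dots,Z_\ell)$ they define
\[
u_0(\bZ)=1,\qquad a_j(\bZ)=u_{j-1}(\bZ)\otimes Z_j,\qquad u_j(\bZ)=A_ja_j(\bZ).
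\]
Thus $a_j$ has dimension at most $Kd$, and $u_j(\bZ)=U_j(Z_1\otimes\dots\otimes Z_j)$ for a matrix $U_j$ with orthonormal rows, where $U_0=1$. The matrix $U_j$ is never formed. We write $a_j(z)$ and $u_j(z)$ for the values at the block $(z,\dots,z)$.

\medskip
\noindent\textbf{Construction of $A_j$}, given $A_1,\dots,A_{j-1}$:
\begin{enumerate}
\item \textsc{Test}: An observation \emph{passes test $j$} if $|\ip{a_j(\bZ^{2i-1})}{a_j(\bZ^{2i})}|\le\Theta$ for $i=1,2,3,4$.
\item \textsc{Average}: Over $N=\lceil9\ell Kd\Lambda^2e^{\ell}\delta^{-4}\rceil$ fresh observations, average the matrices
\[
\one\{\text{test $j$ is passed}\}\,a_j(\bZ^9)a_j(\bZ^{10})^\top .
\]
Let $\hat M_j$ be the symmetric part of the average.
\item \textsc{Project}: If $a_j$ has dimension at most $K$, let $A_j=I$. Otherwise let the rows of $A_j$ be orthonormal eigenvectors for the $K$ largest eigenvalues of $\hat M_j$.
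\end{enumerate}
The construction takes time $e^{O(\ell)}$, and so does evaluating the $u_j$ or applying the tests. Let $\psi_j(z)$ be the probability, given $z$, that a new observation passes test $j$. Let $\psi(z)\le\psi_j(z)$ be the probability that it passes all $\ell$ tests.

\begin{proposition}\label{prop}
There is an absolute constant $B\ge2$ such that the following hold with probability at least $1-e^{-\ell}$.
\begin{enumerate}
\item[(i)] If $|z|\le1$, then $\psi(z)\ge1/2$.
\item[(ii)] For every measure $\rho'\le\rho$ supported on the unit ball and every $j\le\ell$,
\[
\Big|(I-U_j^\top U_j)\int z^{\otimes j}\dd\rho'(z)\Big|^2\le2\ell\delta .
\]
\item[(iii)] For every unit vector $e$,
\[
\int\psi(z)\ip ze^2\,\one\{|\ip ze|\ge B\}\dd\rho(z)\le e^{-\ell}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Condition on $A_1,\dots,A_{j-1}$. For one block, $\E[a_j(\bZ)\mid z]=a_j(z)$ and
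\[
S_j(z):=\E[a_j(\bZ)a_j(\bZ)^\top\mid z]=(U_{j-1}\otimes I)(zz^\top+I)^{\otimes j}(U_{j-1}\otimes I)^\top .
\]
The statistic $W=\ip{a_j(\bZ^1)}{a_j(\bZ^2)}$ satisfies $\E[W^2\mid z]=\|S_j(z)\|_F^2$. If $|z|\le1$, then $\|S_j(z)\|\le2^j$, so this is at most $4^\ell Kd$. By Markov's inequality, each of the $4\ell$ inequalities in the tests then fails with probability at most $9^{-\ell}\le1/(8\ell)$. This proves (i).

Now let $z$ be arbitrary. The statistic $W$ is linear in each of $2j$ independent Gaussian vectors. Lemma~\ref{lem:smallball}, applied to the four independent copies of $W$, gives
\begin{equation}\label{eq:filter}
\psi_j(z)\le\Big(C_0^{2j}\sqrt{\Theta/\|S_j(z)\|_F}\Big)^4\le\frac{\Lambda^2}{\|S_j(z)\|_F^2}.
\end{equation}
Since $\psi_j\le\sqrt{\psi_j}$ and $a_j(z)a_j(z)^\top\preceq S_j(z)$, it follows that
\begin{equation}\label{eq:trace}
\psi_j(z)\,|a_j(z)|^2\le\Lambda\qquad\text{for all }z .
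\end{equation}
The blocks are independent given $z$, so each matrix averaged in step 2 has mean
\[
M_j=\int\psi_j(z)\,a_j(z)a_j(z)^\top\dd\rho(z).
\]
By \eqref{eq:filter}, its expected squared Frobenius norm is $\int\psi_j(\tr S_j)^2\dd\rho\le Kd\Lambda^2$. Chebyshev's inequality and a union bound show that $\|\hat M_j-M_j\|\le\delta^2/3$ for all $j$, with probability at least $1-e^{-\ell}$. We work on this event.

By \eqref{eq:trace}, $\tr M_j\le\Lambda$, so the $(K+1)$-st eigenvalue of $M_j$ is at most $\Lambda/K\le\delta^2/3$. By Weyl's inequality that of $\hat M_j$ is at most $2\delta^2/3$. Hence $M_j\preceq\delta^2I$ on the kernel of $A_j$. In terms of the residual $b_j(z)=(I-A_j^\top A_j)a_j(z)$, this says that
\begin{equation}\label{eq:res}
\int\psi_j(z)\ip{b_j(z)}y^2\dd\rho(z)\le\delta^2|y|^2\qquad\text{for all }y .
\end{equation}
Note that $b_1=0$, because $K\ge d$, and that $|u_j(z)|,|b_j(z)|\le|z|^j$. Computing $\ip{a_j(z)}{a_j(z')}$ in two ways gives
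\[
\ip{u_{j-1}(z)}{u_{j-1}(z')}\ip z{z'}=\ip{u_j(z)}{u_j(z')}+\ip{b_j(z)}{b_j(z')} .
\]
By induction,
\begin{equation}\label{eq:tele}
\ip z{z'}^j=\ip{u_j(z)}{u_j(z')}+\sum_{i=2}^j\ip{b_i(z)}{b_i(z')}\ip z{z'}^{j-i}.
\end{equation}

For (ii), let $m_j=\int z^{\otimes j}\dd\rho'$ and integrate \eqref{eq:tele} against $\rho'\otimes\rho'$:
\[
|m_j|^2-|U_jm_j|^2\le\sum_{i=2}^j\iint|\ip{b_i(z)}{b_i(z')}|\dd\rho'(z)\dd\rho'(z').
\]
By (i), $\dd\rho'\le2\psi_i\dd\rho$. So by \eqref{eq:res} and Cauchy--Schwarz, each inner integral is at most $\sqrt2\,\delta$. This proves (ii).

For (iii), apply \eqref{eq:tele} with $j=\ell$ and $z'=e$, and divide by $|\ip ze|^{\ell-2}$. When $|\ip ze|\ge B$, this yields
\[
\ip ze^2\le B^{2-\ell}|u_\ell(z)|+\sum_{i=2}^\ell B^{2-i}|\ip{b_i(z)}{b_i(e)}| .
\]
Integrate against $\psi\dd\rho$. By \eqref{eq:trace}, \eqref{eq:res} and Cauchy--Schwarz, the right side contributes at most $B^{2-\ell}\sqrt\Lambda+2\delta$. Since $\ell\ge4$ and $\Lambda\le e^{C\ell}$, this is at most $e^{-\ell}$ for a large enough absolute constant $B$.
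\end{proof}

\subsection{Proof of Theorem~\ref{thm:list}}

Let $\ell=\lceil3\log(d/w)\rceil$ and $s=10\ell$. We may assume that $r\le\sqrt s$. Otherwise put $\sigma=r/\sqrt s$, replace each sample $X$ by $(X+\sqrt{\sigma^2-1}\,g')/\sigma$ with a fresh standard Gaussian $g'$, and multiply the output by $\sigma$.

For each sample $X$, let $X^\pm=X\pm g'$ with a fresh standard Gaussian $g'$. Given $\mu$, these are independent with law $N(\mu,2I_d)$. For two samples $X,X_0$ with means $\mu,\mu_0$, Lemma~\ref{lem:split} shows that $\spl((X^+-X_0^+)/2)$ is an observation with hidden vector
\[
z=\frac{\mu-\mu_0}{2\sqrt s}.
\]
Run the construction of Section~\ref{sec:compress} on such observations, and assume that the conclusions of Proposition~\ref{prop} hold.

A \emph{trial} draws one sample $X_0$, called the seed, and $N'=\lceil Cds/w^2\rceil$ further samples. It accepts a sample $X$ if $\spl((X^+-X_0^+)/2)$ passes all the tests. It returns the average of $X^-$ over the accepted samples, or $0$ if there are none. The list consists of the results of $J=\lceil36w^{-1}\log(1/w)\rceil$ independent trials.

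Fix a ball $\mathcal B$ with center $a$, radius $r$ and $\pi(\mathcal B)\ge w$. We claim that a trial returns a point within $C\sqrt s$ of $a$ with probability at least $w/12$. Condition on $\mu_0\in\mathcal B$, which has probability at least $w$. Let $\chi(\mu)$ be the probability of accepting a sample with mean $\mu$, given $X_0^+$. This is a random function, and its expectation over the seed is
\[
\bar\chi(\mu)=\frac1{\pi(\mathcal B)}\int_{\mathcal B}\psi\Big(\frac{\mu-\mu_0}{2\sqrt s}\Big)\dd\pi(\mu_0).
\]
For a unit vector $e$, put $t_e(\mu)=|\ip{\mu-a}e|\,\one\{|\ip{\mu-a}e|\ge4B\sqrt s\}$. If $t_e(\mu)>0$ and $\mu_0\in\mathcal B$, then $|\ip ze|\ge t_e(\mu)/(4\sqrt s)\ge B$. Proposition~\ref{prop}(iii) therefore gives
\begin{equation}\label{eq:te}
\int\bar\chi\,t_e^2\dd\pi\le16s\,e^{-\ell}/w\le16sw^2 .
\end{equation}
Summing over the coordinate directions gives $\int\bar\chi\,|\mu-a|^2\dd\pi\le Cds$.

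We show that, with probability at least $1/6$, the seed satisfies
\begin{equation}\label{eq:good}
\int\chi\dd\pi\ge\frac w4,\qquad\int\frac{\chi^2}{\bar\chi}\dd\pi\le12,\qquad\int\chi\,|\mu-a|^2\dd\pi\le12Cds,
\end{equation}
where $0/0=0$. The variable $\pi(\mathcal B)^{-1}\int_{\mathcal B}\chi\dd\pi$ lies in $[0,1]$ and has mean at least $1/2$ by Proposition~\ref{prop}(i). So the first inequality holds with probability at least $1/3$. Since $\chi^2\le\chi$, the second integral has mean at most $1$. By Markov's inequality, each of the last two inequalities fails with probability at most $1/12$.

Fix a seed satisfying \eqref{eq:good}. By Cauchy--Schwarz and \eqref{eq:te}, for all unit vectors $e$ simultaneously,
\[
\int\chi\,t_e\dd\pi\le\Big(\int\frac{\chi^2}{\bar\chi}\dd\pi\Big)^{1/2}\Big(\int\bar\chi\,t_e^2\dd\pi\Big)^{1/2}\le14w\sqrt s .
\]
Given $\mu$, the vector $X^-$ is independent of acceptance. Its mean given acceptance is thus $c=\int\mu\chi\dd\pi/\int\chi\dd\pi$, and
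\[
|c-a|=\sup_{|e|=1}\ip{c-a}e\le4B\sqrt s+\frac{14w\sqrt s}{w/4}=(4B+56)\sqrt s .
\]
By \eqref{eq:good}, a sample is accepted with probability at least $w/4$, and $\E[\,|X^--a|^2\mid\text{accepted}]\le Cds/w$. If the constant in $N'$ is large enough, Chebyshev's inequality shows that with probability at least $1/2$ at least $wN'/8$ samples are accepted and their average is within $1$ of $c$. This proves the claim.

Finally, take a maximal family of disjoint balls of radius $r$ and measure at least $w$. It has at most $1/w$ members. The list contains a point within $C\sqrt s$ of each of their centers, except with probability at most
\[
e^{-\ell}+w^{-1}(1-w/12)^J\le w^3+w^2\le w .
\]
Any other ball of radius $r$ and measure at least $w$ meets a member of the family, so the two centers are within $2r$ of each other. The total time is $e^{O(\ell)}=(d/w)^{O(1)}$. \qed

\subsection{Proof of Theorem~\ref{thm:main}}

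We can now describe the estimator in full.

\medskip
\noindent\textbf{Construction of $\tilde f$} (\textit{formal version}):
\begin{enumerate}
\item \textsc{Locate}: Apply Theorem~\ref{thm:list} with $w=\eps^2/k$ to get a list $\mathcal C$ of $J$ centers. Put $R=r+C(r+\sqrt{\log(d/w)})$, with the constant of that theorem, which we take to be at least $1$. Let $\ell=\lceil C'(R^2+\log(J/\eps))\rceil$ for a large absolute constant $C'\ge6$, and let $s=10\ell$.
\item \textsc{Compress}: For each $c\in\mathcal C$, run the construction of Section~\ref{sec:compress} on observations $\spl(X-c)$. For $0\le j\le\ell$, let $p_{c,j}(y)$ be the average of $u_j$, evaluated at the first block of $\spl(y)$, over $T=\lceil K(\ell+1)e^{2s+3\ell}\rceil$ independent draws of $(g_1,\dots,g_s)$. The draws are stored, so $p_{c,j}$ is a fixed vector of polynomials. Let $p_c=(p_{c,0},\dots,p_{c,\ell})$.
\item \textsc{Fit}: Define
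\[
\nu(x)=\frac1J\sum_{c\in\mathcal C}\varphi(x-c),\qquad G(x)=\Big(\frac{\varphi(x-c)}{\nu(x)}\,p_c(x-c)\Big)_{c\in\mathcal C}.
\]
Apply Lemma~\ref{lem:fit} below with $\eta=2\eps^2$ to obtain a function $q$.
\end{enumerate}
\textbf{Return}: $\tilde f=q\nu$.

\medskip
Since $\ell=O(\log P)$, the first two steps take time $P^{O(1)}$, and $G$ can be stored and evaluated at this cost. The next lemma shows that $p_c$ captures the part of $f$ that originates near $c$.

\begin{lemma}\label{lem:local}
Fix $c\in\mathcal C$ and a measure $\pi_c\le\pi$ supported within distance $R$ of $c$. Put $F_c(y)=(\pi_c*\varphi)(c+y)/\varphi(y)$. With probability at least $1-2e^{-\ell}$, we have $\E_\varphi|p_c|^2\le4(\ell+1)K$, and there is a vector $\theta_c$ with $|\theta_c|\le e^s$ and
\[
\|F_c-\ip{\theta_c}{p_c}\|_{L_2(\varphi)}\le3\cdot2^{-\ell/2}.
\]
\end{lemma}

\begin{proof}
The hidden vector of $\spl(X-c)$ is $z=(\mu-c)/\sqrt s$, and $|z|\le R/\sqrt s\le1$ on the support of $\pi_c$. Let $m_j=\int z^{\otimes j}\dd\pi_c$. By \eqref{eq:gen}, with $H_j$ the Hermite tensors,
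\[
F_c=\sum_{j\ge0}\frac{s^{j/2}}{j!}\ip{m_j}{H_j},\qquad s^{j/2}|m_j|\le R^j .
\]
By Lemma~\ref{lem:hermite}, the mean of $p_{c,j}$ over the stored draws is $\bar p_j=s^{-j/2}U_jH_j$. Define $\theta_j=s^jU_jm_j/j!$ and $\theta_c=(\theta_0,\dots,\theta_\ell)$. Then $|\theta_c|\le\sum_js^j/j!\le e^s$, and
\[
\ip{\theta_j}{\bar p_j}=\frac{s^{j/2}}{j!}\ip{U_j^\top U_jm_j}{H_j}.
\]
On the event of Proposition~\ref{prop}, part (ii) and the orthogonality of the $H_j$ give
\[
\Big\|F_c-\sum_{j\le\ell}\ip{\theta_j}{\bar p_j}\Big\|_{L_2(\varphi)}^2
\le\sum_{j>\ell}\frac{R^{2j}}{j!}+2\ell\delta\sum_{j\le\ell}\frac{s^j}{j!}
\le2^{-\ell}+2\ell e^{-2\ell}\le2\cdot2^{-\ell}.
\]
Here we used $\ell\ge6R^2$, so that $R^{2j}/j!\le(e/6)^j\le2^{-j}$ for $j>\ell$.

If $y\sim\varphi$, the entries of $\spl(y)$ are independent standard Gaussians, so $\E|u_j|^2\le K$. Hence $\E_\varphi|\bar p_j|^2\le K$, and $\E_\varphi|p_{c,j}-\bar p_j|^2$ has mean at most $K/T$ over the stored draws. By Markov's inequality, with probability at least $1-e^{-\ell}$,
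\[
\sum_{j\le\ell}\E_\varphi|p_{c,j}-\bar p_j|^2\le e^{-2s-2\ell}.
\]
This gives the bound on $\E_\varphi|p_c|^2$. It also shows that replacing $\bar p_j$ by $p_{c,j}$ changes the approximation by at most $e^{-\ell}$ in $L_2(\varphi)$.
\end{proof}

Assume that the first step succeeds. The balls of Assumption~\ref{ass} with measure below $w$ have total measure at most $\eps^2$. Each of the other balls lies within distance $R$ of a single center. We can therefore restrict $\pi$ to disjoint sets and obtain measures $\pi_c$ as in Lemma~\ref{lem:local}, such that
\[
f_0=\sum_c\pi_c*\varphi\quad\text{satisfies}\quad0\le f_0\le f,\qquad\int f_0\ge1-2\eps^2 .
\]
Assume that the conclusion of Lemma~\ref{lem:local} holds for every $c$, and let $\theta=(\theta_c)_c$. Since $\varphi(x-c)\le J\nu(x)$, every function $h$ satisfies
\[
\big\|h(\cdot-c)\,\varphi(\cdot-c)/\nu\big\|_{L_2(\nu)}\le\sqrt J\,\|h\|_{L_2(\varphi)}.
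\]
It follows that $\E_\nu|G|^2\le4J^2(\ell+1)K$, that $|\theta|\le\sqrt Je^s$, and that
\[
\|f_0/\nu-\ip\theta G\|_{L_2(\nu)}\le3J^{3/2}2^{-\ell/2}\le2\eps^2
\]
when $C'$ is large. So Lemma~\ref{lem:fit} applies with $V=4J^2(\ell+1)Ke^s=P^{O(1)}$, and gives
\[
\|\tilde f-f\|_1\le20\sqrt2\,\eps\le30\,\eps .
\]
The probability of failure is at most $w+2Je^{-\ell}+0.01\le0.1$. The bounds on time and space follow from those for $G$ and from Lemma~\ref{lem:fit}.

To sample, let $L=3V^3/\eps$, draw $x\sim\nu$, and accept it with probability $\min(q(x),L)/L$. Since $\E_\nu(q-L)_+\le\E_\nu q^2/L\le\eps$, the function $\min(q,L)\nu$ is within $31\eps$ of $f$ in $L_1$. Thus $O(L)$ attempts are needed in expectation, and the accepted point has a law within $O(\eps)$ of $f$. \qed

\subsection{Stability of the fit}

It remains to fit $f$ in a linear space. A bounded projection onto the span of $G$ could multiply the mass of $f-f_0$ by a power of the dimension of that span, which is much larger than $1/\eps^2$. The following lemma avoids any such loss. It does not use the Gaussian structure.

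\begin{lemma}\label{lem:fit}
Let $f$ and $\nu>0$ be densities from which we can sample, let $G:\R^d\to\R^m$, and let $0<\eta\le1\le V$. Suppose that $\E_\nu|G|^2\le V$, and that there are a function $f_0$ and a vector $\theta$ with
\[
0\le f_0\le f,\qquad\int f_0\ge1-\eta,\qquad|\theta|\le V,\qquad\|f_0/\nu-\ip\theta G\|_{L_2(\nu)}\le\eta .
\]
Put $\tau=\eta/\sqrt V$. Using $(mV/\eta)^{O(1)}$ samples, evaluations of $G$ and further operations, one can find $Q\succeq0$ such that
\[
q=\big(\eta^2+\tau^2|G|^2+G^\top QG\big)^{1/2}
\]
satisfies $\E_\nu q^2\le3V^3$ and, with probability at least $0.99$, $\|q\nu-f\|_1\le20\sqrt\eta$.
\end{lemma}

\begin{proof}
Let $\mathcal Q=\{Q\succeq0:\tr Q\le V^2\}$, and write $q_Q$ for the function above. Then $\E_\nu q_Q^2\le3V^3$ on $\mathcal Q$. Also $q_Q\ge q_0\ge\max(\eta,\tau|G|)$ and $\E_\nu q_0\le2\eta$. Consider the objective
\[
\mathcal L(Q)=\E_\nu q_Q-\E_f\log\frac{q_Q}{q_0},\qquad
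\nabla\mathcal L(Q)=\frac12\Big(\E_\nu\frac{GG^\top}{q_Q}-\E_f\frac{GG^\top}{q_Q^2}\Big).
\]
It is not convex. We show that an approximate stationary point can be found efficiently, and that every such point is accurate.

We have $\mathcal L(0)\le2\eta$, and $\mathcal L\ge-\frac12\log(1+V^2/\tau^2)\ge-V/\tau$ on $\mathcal Q$. The first term of $\mathcal L$ is concave. Along a segment from $Q$ to $Q'$ in $\mathcal Q$, the second derivative of the second term is at most $\frac12\|Q'-Q\|^2/\tau^4\le\Gamma/2$, where $\Gamma=V^4/\tau^4$. So for $0\le\gamma\le1$,
\begin{equation}\label{eq:descent}
\mathcal L(Q+\gamma(Q'-Q))\le\mathcal L(Q)+\gamma\ip{\nabla\mathcal L(Q)}{Q'-Q}+\gamma^2\Gamma/4 .
\end{equation}

Start at $Q=0$. In each round, estimate the gradient by a matrix $\hat\nabla$, to within $\eta/(2V^2)$ in operator norm. This determines $\ip{\nabla\mathcal L(Q)}{Q'-Q}$ to within $\eta$ for all $Q'\in\mathcal Q$. Minimize $\ip{\hat\nabla}{Q'-Q}$ over $Q'\in\mathcal Q$, which is an eigenvalue computation. Stop if the minimum is at least $-2\eta$. Otherwise move toward the minimizer with $\gamma=\eta/\Gamma$.

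By \eqref{eq:descent}, each move lowers $\mathcal L$ by at least $\eta^2/(2\Gamma)$, so we stop within $(V/\eta)^{O(1)}$ rounds. The two random matrices in the gradient have Frobenius norms at most $|G|/\tau$ and $1/\tau^2$. By Chebyshev's inequality, polynomially many fresh samples per round make all the estimates accurate with probability at least $0.99$. The final $Q$ then satisfies
\[
\ip{\nabla\mathcal L(Q)}{Q'-Q}\ge-3\eta\qquad\text{for all }Q'\in\mathcal Q .
\]

Take $Q'=\theta\theta^\top$, and write $q=q_Q$ and $h=\ip\theta G$. Since $G^\top(Q'-Q)G=h^2-q^2+q_0^2$, we obtain
\[
\E_f\frac{h^2}{q^2}-\E_\nu\frac{h^2}q\le6\eta+1-\E_\nu q+\E_\nu\frac{q_0^2}q\le8\eta+1-\E_\nu q .
\]
The integrand $h^2/q^2$ is nonnegative, so the inequality remains true with $f_0$ in place of $f$. This is why the contamination does no harm. Put $\alpha=f_0/(q\nu)$ and $\beta=h/q$. Then
\[
\E_\nu[q\beta^2(\alpha-1)]\le8\eta+1-\E_\nu q,\qquad\E_\nu[q(\alpha-1)]\ge1-\eta-\E_\nu q .
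\]
Subtracting gives
\begin{equation}\label{eq:stat}
\E_\nu\big[q(\beta^2-1)(\alpha-1)\big]\le9\eta .
\end{equation}

For $\alpha\ge0$, $\beta\in\R$ and $\Delta=|\alpha-\beta|$, we have
\begin{equation}\label{eq:pointwise}
(\beta^2-1)(\alpha-1)\ge(\alpha-1)^2-2\Delta-4\Delta^2 .
\end{equation}
If $\alpha\le1$, this follows from $\beta^2\le\alpha^2+2\Delta+\Delta^2$ and $1-\alpha^2\ge1-\alpha$. If $\alpha>1$ and $\Delta\le(\alpha-1)/2$, it follows from $\beta^2-1\ge\alpha-1$. In the remaining case $0<\alpha-1<2\Delta$, so the left side is at least $-2\Delta$ and the right side is at most $-2\Delta$.

Since $q\Delta=|f_0/\nu-h|$ and $q\ge\eta$, both $\E_\nu[q\Delta]$ and $\E_\nu[q\Delta^2]$ are at most $\eta$. So \eqref{eq:stat} and \eqref{eq:pointwise} give $\E_\nu[q(\alpha-1)^2]\le15\eta$. Let $x=\|q\nu-f_0\|_1=\E_\nu[q|\alpha-1|]$. By Cauchy--Schwarz,
\[
x^2\le15\eta\,\E_\nu q\le15\eta(1+x).
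\]
Hence $x\le15\eta+\sqrt{15\eta}$, and $\|q\nu-f\|_1\le x+\eta\le20\sqrt\eta$.
\end{proof}

\section{\uppercase{Clustering at the optimal separation}}

Regev and Vijayaraghavan \cite{RV} showed that the means of a mixture of $k$ Gaussians cannot in general be recovered from polynomially many samples when their separation is $o(\sqrt{\log k})$. Separation $O(\sqrt{\log k})$ is enough in quasi-polynomial time \cite{HL,KSS,DKS18}. In polynomial time, \cite{LL} requires $(\log k)^{1/2+c}$, and \cite{DK25} reaches the optimal order when the largest distance between means is comparable to the smallest. Theorem~\ref{thm:list} gives the optimal order without that condition.

\begin{corollary}
Suppose that $\pi$ is discrete and that each atom has mass at least $w$, where $w\le1/100$. Let $X_i=\mu_i+g_i$, $i\le n$, be samples from $f$. Using further samples and time $(dn/w)^{O(1)}$, one can compute $\hat\mu_1,\dots,\hat\mu_n$ such that, with probability at least $0.9$,
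\[
\max_i|\hat\mu_i-\mu_i|\le D:=C\sqrt{\log(dn/w)} .
\]
If the atoms are more than $4D$ apart, this determines exactly which samples share a mean.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:list} with $r=0$, and let $\hat\mu_i$ be the point of the list nearest to $X_i$. Let $J$ be the length of the list and $t=\sqrt{2\log(100nJ)}$. With probability at least $0.97$, every atom is within $R=C\sqrt{\log(d/w)}$ of the list, and $|\ip{g_i}{c-\mu_i}|\le t|c-\mu_i|$ for all $i$ and all points $c$ of the list.

Choose $c$ with $|c-\mu_i|\le R$, and put $x=|\hat\mu_i-\mu_i|$. Expanding $|X_i-\hat\mu_i|^2\le|X_i-c|^2$ gives $x^2-2tx\le R^2+2tR$, so $x\le R+2t$. Under the separation condition, $\mu_i=\mu_{i'}$ if and only if $|\hat\mu_i-\hat\mu_{i'}|\le2D$.
\end{proof}

When $d$, $n$ and $1/w$ are polynomial in $k$, the separation required is $O(\sqrt{\log k})$.

\appendix
\section{\uppercase{Properties of Gaussian polynomials}}

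The first fact is an inequality of Carbery--Wright type \cite{CW}. We need a constant that is only exponential in the degree, and we include the short proof.

\begin{lemma}[Small values]\label{lem:smallball}
There is an absolute constant $C_0\ge1$ with the following property. Let $Z_1,\dots,Z_j$ be independent Gaussian vectors, and let $W$ be a real function of them that is affine in each one, with $\E W^2>0$. Then for $t>0$,
\[
\Pp(|W|\le t)\le C_0^{\,j}\,\sqrt t\,(\E W^2)^{-1/4}.
\]
\end{lemma}

\begin{proof}
Let $C_0$ be the supremum of $\E|Y|^{-1/2}$ over real Gaussian variables $Y$ with $\E Y^2=1$, including constants. Such a variable has standard deviation at least $1/2$ or mean at least $\sqrt3/2$ in absolute value. In both cases its law has a uniformly bounded density on $[-1/4,1/4]$, so $C_0$ is finite.

If $Y_1,\dots,Y_m$ are Gaussian and not all zero, then $\sum Y_i^2/\sum\E Y_i^2$ is a convex combination of the variables $Y_i^2/\E Y_i^2$. By convexity of $x^{-1/4}$,
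\[
\E\Big(\sum Y_i^2\Big)^{-1/4}\le C_0\Big(\sum\E Y_i^2\Big)^{-1/4}.
\]
Let $V_i=\E[W^2\mid Z_1,\dots,Z_i]$. Expand $W$ in an orthonormal basis of the functions that are affine in each of $Z_{i+1},\dots,Z_j$. This writes $V_i$ as a finite sum of squares of affine functions of $Z_i$, whose coefficients depend on $Z_1,\dots,Z_{i-1}$. Hence
\[
\E\big[V_i^{-1/4}\mid Z_1,\dots,Z_{i-1}\big]\le C_0V_{i-1}^{-1/4}.
\]
Iterating gives $\E|W|^{-1/2}\le C_0^{\,j}(\E W^2)^{-1/4}$, and Markov's inequality finishes the proof.
\end{proof}

The Hermite tensors are the symmetric tensors $H_j(y)$ defined by
\begin{equation}\label{eq:gen}
\frac{\varphi(y-v)}{\varphi(y)}=e^{\ip vy-|v|^2/2}=\sum_{j\ge0}\frac{\ip{v^{\otimes j}}{H_j(y)}}{j!}.
\end{equation}
The series converges in $L_2(\varphi)$, uniformly for bounded $v$.

\begin{lemma}[Hermite tensors]\label{lem:hermite}
Entries of $H_i$ and $H_j$ are orthogonal in $L_2(\varphi)$ for $i\ne j$, and $\E_\varphi\ip A{H_j}^2\le j!\,|A|^2$ for every tensor $A$ of order $j$. If $(Z_1,\dots,Z_s)=\spl(y)$ for a fixed $y$ and $j\le s$, then
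\[
\E[Z_1\otimes\dots\otimes Z_j]=s^{-j/2}H_j(y).
\]
\end{lemma}

\begin{proof}
The inner product in $L_2(\varphi)$ of the functions \eqref{eq:gen} for $v$ and $v'$ is $e^{\ip v{v'}}$. Comparing coefficients gives the orthogonality, and gives $\E_\varphi\ip A{H_j}^2=j!\,|A|^2$ for symmetric $A$. Symmetrizing a tensor preserves $\ip A{H_j}$ and does not increase $|A|$.

Both sides of the last identity are polynomials in $y$. When $y\sim N(v,I_d)$, both have mean $(v/\sqrt s)^{\otimes j}$, by Lemma~\ref{lem:split} and by \eqref{eq:gen} respectively. Gaussian smoothing preserves the leading terms of a polynomial, so it is injective on polynomials, and the two sides agree.
\end{proof}

\end{document}
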